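# Harer stability and the strong Franchetta theorem for Hurwitz spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $i$-th integral homology group of the space of connected, simply branched, degree $d$ covers of the plane with $n$ branch points is stable for $n\ge 3i+2d$. It follows that the Hurwitz space of simply branched genus $g$ covers of the line has no rational cohomology in degrees $0<i\le(2g-2)/3$, whatever the degree of the covers. We also prove the strong Franchetta theorem for Hurwitz spaces of every degree $d\ge3$ and genus $g\ge3$.

## 1. Introduction

The strong Franchetta theorem says that the only rational sections of the universal Picard variety over $\mathcal M_g$ are the powers of the canonical bundle. Woolf [Wo] proved an analogue for curves moving in a linear system. Both results say that a natural family of curves carries only the obvious classes. For $\mathcal M_g$, the basis of this principle in all cohomological degrees is Harer's stability theorem [H], which holds for $i\le(2g-2)/3$ by [B, RW]. We establish the same range for branched covers of the line.

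Fix $d\ge2$. Let $c\subset S_d$ be the set of transpositions, and put $\tau=(12)$. The braid group $B_n$ acts on *words* $w\in c^n$ by the moves $(a,b)\mapsto(aba^{-1},a)$ on adjacent letters. A word is *connected* if its letters generate $S_d$. The connected words define a covering space
$$\mathrm{CHur}_n\to \mathrm{Conf}_n=\mathrm{Conf}_n(\mathbb C).$$
It parametrizes connected simply branched degree $d$ covers of $\mathbb C$, with the sheets labelled at a base point near infinity. Appending $\tau$ defines the stabilization map $\mathrm{CHur}_n\to\mathrm{CHur}_{n+1}$.

Let $\mathcal P_{d,g}$ be the moduli space of connected simply branched covers $f:C\to\mathbb P^1$ of degree $d$ and genus $g$. Let $\mathcal H_{d,g}=[\mathcal P_{d,g}/\mathrm{PGL}_2]$.

### Previous results

Building on Ellenberg–Venkatesh–Westerland [EVW], Landesman and Levy [LL1] proved that $H_i(\mathrm{CHur}_n)$ stabilizes for $n>I(d)\,i+J(d)$. They also computed the stable homology with $d!$ inverted. Their bounds grow rapidly with $d$.

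Ma [Ma] obtained much better rational ranges. For $d=3$, for example, a computer calculation gives slope $9/29$, where slope $s$ means stability for $i\le sn-\text{const}$. These slopes deteriorate as $d$ grows. Ma conjectures slope $1/3$, which is slope $2/3$ in the genus [Ma, Conjecture 1.11].

The Picard rank conjecture asserts that $\mathrm{Pic}(\mathcal H_{d,g})\otimes\mathbb Q=0$. It was proved for $d\le5$ by Deopurkar–Patel [DP], for $d\ge g$ by Mullane [Mu], for $g\gg d$ in [LL1], and in general by Wen [We]. Wen's topological argument treats rational homology in degrees $i\le2$, for $d\ge 6$ and $g\ge9$.

### New results

**Theorem A.** *For all $d\ge2$ and $i\ge0$, the map*
$$H_i(\mathrm{CHur}_n;\mathbb Z)\to H_i(\mathrm{CHur}_{n+1};\mathbb Z)$$
*is surjective for $n\ge3i+2d-3$ and bijective for $n\ge3i+2d$.*

This establishes the conjectured slope $1/3$ for every $d$, with integer coefficients. The bound is attained for $d=3$ and $i=1$: by the computations in [Ma, §1.1], $H_1$ is not yet stable at $n=8$. We do not claim that the additive constant is optimal for every pair $(d,i)$.

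**Theorem B.** *For every $d\ge2$,*
$$H^i(\mathcal H_{d,g};\mathbb Q)=0\qquad\text{for }\ 0<i\le\frac{2g-2}{3}.$$

The cases $i=1,2$ are the cohomological form of the Picard rank conjecture, here for $g\ge4$. Theorem B extends it to all cohomological degrees, in a range independent of $d$.

**Theorem C.** *Let $d\ge3$ and $g\ge3$. The group of rational sections of the relative Picard scheme of the universal curve over $\mathcal P_{d,g}$ is freely generated by $\omega_C$ and $f^*\mathcal O(1)$.*

Such questions were studied by Ciliberto [Ci] for families with general moduli. Theorem C includes the Hurwitz spaces that do not dominate $\mathcal M_g$.

Theorem A also bears on counting degree $d$ $S_d$-extensions of $\mathbb F_q(t)$ with squarefree discriminant, for $q$ large and prime to $d!$. By the standard trace formula argument [Ma, §1.1.1], slope $s$ gives error exponent $1-s/2+\varepsilon$. Slope $1/3$ therefore gives $5/6+\varepsilon$ for every $d$. The exponents in [Ma] for $d=5,6,7$ are $0.886$, $0.917$ and $0.947$.

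### Results used

A *tether* in a disc with $n$ marked points is an arc from a fixed boundary point to a marked point. A *system* of tethers is an isotopy class of tethers that end at distinct marked points and meet only at the base point.

**(F1)** For $n\ge1$, the simplicial complex of tether systems is contractible ([Da]; see also [HV, §3]).

**(F2)** (Clebsch.) For even $n\ge 2d-2$, the connected words with product $1$ form a single braid orbit.

**(F3)** [LL1, Theorem 1.4.2.] For fixed $d,i$ and $n\gg0$, each component $Z$ of $\mathrm{CHur}_n$ satisfies $H_i(Z;\mathbb Q)\cong H_i(\mathrm{Conf}_n;\mathbb Q)$ via the projection.

**(F4)** Let $U_n$ parametrize a point of $\mathrm{CHur}_n$ together with a point of the covering curve over an unbranched point of $\mathbb C$. Let $\mathrm{Conf}_{n,1}$ be the configuration space of $n$ unordered points and one further point. For fixed $d,i$ and $n\gg0$, the projection from each component of $U_n$ to $\mathrm{Conf}_{n,1}$ is an isomorphism on $H_i(-;\mathbb Q)$.

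Statement (F4) is the theorem on stable homology "in all directions" of [LL2, §1.4]. It is applied to the rack $c\sqcup\{1,\dots,d\}$, in which transpositions act in the natural way and the other elements act trivially.

We also use Arnold's results that $H_i(\mathrm{Conf}_n)$ is stable for $n\ge2i$, and that $\mathrm{Conf}_n$ has the rational homology of a circle for $n\ge2$. The proof of Theorem A needs only (F1).

### Method

We show that the complex of tethers with monodromy $\tau$ and connected complement is highly acyclic. It is the analogue for covers of the disordered arc complex of Harr–Vistrup–Wahl [HVW].

There are two new steps. The first is an exact vanishing theorem for Tor groups attached to two Young subgroups (§3). It is motivated by the two-sided bar constructions that [LL1] studies after localization. The second is an induction that removes one sheet at a time from the allowed monodromies, at the cost of one branch point per sheet (§4).

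## 2. Algebraic setup

Fix a field $\Bbbk$. An *object* $X$ is a sequence of $\Bbbk B_n$-modules
$$X_n=\bigoplus_{w\in c^n}X(w)\qquad(n\ge0),\qquad bX(w)=X(bw).$$
We call $n$ the *weight*. The sum of the $X(w)$ over connected words is a natural direct summand, the *connected part* of $X$.

Objects form an abelian category with tensor product
$$(X\otimes Y)_n=\bigoplus_{k+l=n}\mathrm{Ind}_{B_k\times B_l}^{B_n}\,X_k\otimes_\Bbbk Y_l .$$
For $x\in X(u)$ and $y\in Y(v)$, the element $b[x|y]$ lies over the word $b(uv)$. The tensor product is exact in each variable. Its unit is $\Bbbk$ in weight zero.

Every braid-invariant set of words spans an object. All words together span an algebra $R$ under concatenation. The connected words span a two-sided ideal $M$.

A *Young subgroup* of $S_d$ is a subgroup generated by transpositions. Equivalently, it is the product of the symmetric groups on the blocks of a set partition. Young subgroups are closed under conjugation and intersection.

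For a Young subgroup $K$, let $R_K$ be spanned by the words with all letters in $K$, and let $V_K$ be its weight one part. Then $R_K$ is both a subalgebra and a quotient algebra of $R$. We regard it as an $R$-bimodule through the quotient map, so letters outside $K$ act by zero.

Modules of the form $R_K\otimes U$ are flat over $R_K$, and Tor and derived tensor products are defined as usual. Reversing words, and sending the braid generator $\sigma_i$ to $\sigma_{n-i}^{-1}$, reverses tensor products and preserves $M$ and all $R_K$. So each statement below has a mirror image with left and right interchanged.

### Exchanges

Write $\bar u$ for the product of the letters of $u$. The block crossing $\beta$ takes a word $uv$ to $(\bar u v\bar u^{-1})u$, where conjugation is letter by letter. The *exchange* of two adjacent tensor factors is the invertible map
$$b[u|v]\longmapsto b\beta^{-1}[\bar uv\bar u^{-1}|u].$$
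The following properties are immediate.

- Exchanges satisfy the braid relations.
- Exchanging with a concatenation is the same as exchanging with its two pieces in turn.
- An exchange followed by concatenation equals concatenation.

When a map is described through exchanges, we omit the braid coefficient from its formula, since the description determines it.

### A complex computing Tor

Let $X$ be a right and $Y$ a left $R_K$-module. Put
$$C^K_p(X,Y)=X\otimes V_K^{\otimes p}\otimes Y .$$
Let $\lambda_i$ move the $i$-th letter to the left by exchanges and multiply it into $X$. Let $\rho_i$ move it to the right by exchanges and multiply it into $Y$. With $g_i=a_1\cdots a_i$,
$$\lambda_i[x|a_1|\cdots|a_p|y]=[x\cdot(g_{i-1}a_ig_{i-1}^{-1})\,|a_1|\cdots|\widehat{a_i}|\cdots|a_p|y],$$
$$\rho_i[x|a_1|\cdots|a_p|y]=[x|a_1|\cdots|a_{i-1}|a_ia_{i+1}a_i^{-1}|\cdots|a_ia_pa_i^{-1}|\,a_i\cdot y].$$
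By the properties of exchanges, these *faces* satisfy the cubical identities. Hence $\partial=\sum_i(-1)^{i-1}(\lambda_i-\rho_i)$ is a differential. This is a two-sided, braid-equivariant form of the Koszul complex of [EVW].

For a word $w$ of length $n$ in $K$, we have $C^K_p(R_K,\Bbbk)(w)=\Bbbk[B_n/B_{n-p}]$ for $0\le p\le n$. The cosets correspond to systems of $p$ tethers. The letter $a_i$ is the monodromy along the $i$-th tether, $x$ describes the cover of the complement, and $\lambda_i$ forgets the $i$-th tether. Thus $C^K(R_K,\Bbbk)(w)$ is the augmented chain complex of the tether complex, shifted by one. By (F1), $C^K(R_K,\Bbbk)$ resolves $\Bbbk$.

Any module $Y$ is filtered by weight, and letters act by zero on the graded pieces. The filtration is finite in each weight. So $C^K(R_K,Y)\to Y$ is a flat resolution, and
$$C^K(X,Y)\simeq X\otimes^{L}_{R_K}Y .$$
In particular, the augmentation $C^K(X,R_K)\to X$ is a quasi-isomorphism.

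Call a nonnegatively graded complex *$\varphi$-small* if, for every $p$, its $p$-th homology lives in weights $\le3p+\varphi$.

**Lemma 1.** *Let $A=R_K$. Suppose $\mathrm{Tor}^A_r(\Bbbk,Y)$ lives in weights $\le r+e$ for all $r$.*

1. *If a right module $X$ lives in weights $\le m$, then $\mathrm{Tor}_r^A(X,Y)$ lives in weights $\le m+r+e$.*
2. *If a complex $X$ of right modules is $\varphi$-small, then $X\otimes_A^LY$ is $(\varphi+e)$-small.*

*Proof.* If letters act by zero on $X$, then $\mathrm{Tor}_r(X,Y)=X\otimes\mathrm{Tor}_r(\Bbbk,Y)$. Filtering by weight gives (1). Part (2) follows from (1) and the spectral sequence $\mathrm{Tor}_r(H_qX,Y)\Rightarrow H_{r+q}(X\otimes^L_AY)$. ∎

**Lemma 2.** *For Young subgroups $N\subset K$, the object $\mathrm{Tor}_p^{R_K}(R_N,\Bbbk)$ is concentrated in weight $p$.*

*Proof.* In $C^K(R_N,\Bbbk)$, split the string $a_1,\dots,a_p$ as $vz$, where $v$ is the longest initial string of letters in $N$. Filter by the length of $z$. The face at the first letter of $z$ is zero, and faces at later letters shorten $z$.

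The associated graded complex is therefore $C^N(R_N,\Bbbk)\otimes W$. Here $W\subset\bigoplus_jV_K^{\otimes j}$ is spanned by the strings that are empty or begin outside $N$, placed in degree equal to their weight. Its homology is $W$. ∎

## 3. Vanishing for two Young subgroups

**Proposition 3.** *Let $H,K$ be Young subgroups, not both equal to $S_d$. The connected part of $\mathrm{Tor}_p^R(R_H,R_K)$ is concentrated in weight $p$.*

*Proof.* We use induction on $|H|+|K|$. By reversal we may assume $|H|\le|K|$. If $K=S_d$, the derived tensor product is $R_H$, whose connected part is zero. If $K$ is trivial, so is $H$, and $C_p^{S_d}(\Bbbk,\Bbbk)$ is already concentrated in weight $p$. So assume that $K$ is nontrivial and proper. It is then not normal in $S_d$.

Let $C$ be the connected part of $C^{S_d}(R_H,R_K)$. It has a basis of *cells* $b[x|a_1|\cdots|a_p|y]$, where $x$ is a word in $H$, $y$ is a word in $K$, and all the letters together generate $S_d$. Each face of a cell is a cell or zero. We will embed the homology of $C$ in a sum of similar homologies in which $K$ is replaced by smaller groups.

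**Step 1: a direct sum decomposition.** For a cell, put $H^{(i)}=g_i^{-1}Hg_i$. The face $\lambda_i$ is nonzero exactly when $a_i\in H^{(i-1)}$, or equivalently $a_i\in H^{(i)}$. The face $\rho_i$ is nonzero exactly when $a_i\in K$. Call $a_i$ *blocked* if both faces vanish.

The formulas for the faces show how they affect the pairs $(a_j,H^{(j)})$ of the surviving letters.

- A nonzero $\lambda_i$ changes none of them. Indeed, for $j>i$ it multiplies $g_j$ on the left by an element of $H$.
- A nonzero $\rho_i$ fixes those with $j<i$ and conjugates those with $j>i$ by $a_i\in K$. Indeed, for $j>i$ it replaces $g_j$ by $g_ja_i^{-1}$.

So nonzero faces neither create nor destroy blocked letters. Let $m(s)$ be the position of the $s$-th blocked letter, and put $m(0)=0$.

For every cell there is an $s\ge0$ with $H^{(m(s))}\ne K$. Suppose not. Then $H^{(i)}=K$ for all $i$, by induction on $i$: if $H^{(i-1)}=K$ and $a_i$ is not blocked, then $a_i\in K$. So $H=K$ and every letter of the cell normalizes $K$. These letters generate $S_d$, a contradiction.

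The least such $s$ is unchanged by nonzero faces. This gives a decomposition of complexes $C=\bigoplus_sC(s)$.

Fix $s$. For a cell $e$ of $C(s)$, put $m=m(s)$ and
$$N=N(e)=K\cap H^{(m)}.$$
Since $|H|\le|K|$ and $H^{(m)}\neq K$, this is a proper Young subgroup of $K$. Write
$$e=b[x|u|v|z|y].$$
Here $u$ is the string $a_1,\dots,a_m$, the string $v$ is the longest run of letters in $K$ immediately after $u$, and $z$ is the rest.

**Step 2: two subcomplexes.** Let $Z_1\subset C(s)$ be spanned by the cells for which $y$ has a letter outside $N$. Let $Z_2\supset Z_1$ be spanned by the cells for which $y$ or $v$ has a letter outside $N$.

Suppose a nonzero face $e'$ of $e$ is not in $Z_1$. If $e'=\lambda_ie$, then $N$ and $y$ are unchanged. If $e'=\rho_ie$, then $N(e')$ contains $a_i$ and equals either $N(e)$ or $a_iN(e)a_i^{-1}$. Hence $N(e')=N(e)$ and $a_i\in N(e)$. In both cases $e\notin Z_1$. So $Z_1$ is a subcomplex.

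Suppose moreover that $e'\notin Z_2$. Apart from the deleted letter, the letters of $v$ reappear in the corresponding run of $e'$, possibly conjugated by an element of $N$. So they lie in $N$.

If the deleted letter $a_i$ belongs to $v$, it too lies in $N$. For $\rho_i$ this was just shown. For $\lambda_i$, the preceding letters of $v$ lie in $N\subset H^{(m)}$, so $H^{(i-1)}=H^{(m)}$ and $a_i\in K\cap H^{(m)}$. Thus $e\notin Z_2$, and $Z_2$ is a subcomplex.

**Step 3: $H_p(C(s)/Z_1)$ is concentrated in weight $p$.** By Step 2, $C(s)/Z_1$ is a direct sum of complexes indexed by $N$. In the summand for $N$, the word $y$ lies in $N$, and $\rho_i$ is nonzero exactly when $a_i\in N$. These are the face rules of $C^{S_d}(R_H,R_N)$.

Regard the cells of the connected part of $C^{S_d}(R_H,R_N)$ as cells of $C$. The nonzero faces in $C^{S_d}(R_H,R_N)$ preserve $s$. They change $K\cap H^{(m)}$ only by conjugating it by an element of $N$, so they preserve whether or not it equals $N$.

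The summand for $N$ is therefore a direct summand of the connected part of $C^{S_d}(R_H,R_N)$. Since $|N|<|K|$, the induction hypothesis applies.

**Step 4: $C(s)\to C(s)/Z_2$ is a quasi-isomorphism.** Filter both complexes by the total length of $u$ and $z$. Faces at letters of $u$ or $z$ lower this number. Faces at letters of $v$ preserve it, and leave $u$ unchanged. So only the faces at $v$ survive in the associated graded complexes.

Use inverse exchanges to move $u$ to the left of $x$, and $z$ to the right of $y$:
$$[x|u|v|z|y]\longmapsto[\,u\,|\,\bar u^{-1}x\bar u\,|\,v\,|\,y\,|\,\bar y^{-1}z\bar y\,].$$
The word $\bar u^{-1}x\bar u$ lies in $H^{(m)}$. As $\bar y\in K$, the last string is still empty or begins outside $K$. Let $W$ be the span of such strings, and let $[u]$ be the tensor product of the letters of $u$. Place both in degree equal to their weight.

Exchanges are compatible with concatenation. So after this change of coordinates, a face at $v$ no longer involves $u$ or $z$. The map of associated graded complexes becomes the connected part of a sum, over the possible strings $u$, of the projections
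$$[u]\otimes C^K(R_{H^{(m)}},R_K)\otimes W\longrightarrow[u]\otimes C^N(R_{H^{(m)}},R_N)\otimes W.$$
Both middle factors resolve $R_{H^{(m)}}$. The projection commutes with their augmentations, because letters of $K\setminus N$ act by zero on $R_{H^{(m)}}$. So it is a quasi-isomorphism. The filtrations are finite in each weight, which proves Step 4.

The quasi-isomorphism of Step 4 factors through $C(s)/Z_1$. Hence $H_p(C(s))$ injects into $H_p(C(s)/Z_1)$, and Step 3 completes the proof. ∎

**Corollary 4.** *If $K$ is a proper Young subgroup of $S_d$, then $\mathrm{Tor}_p^R(M,R_K)$ lives in weights $\le p+d-1$.*

For trivial $K$, compare the connected tether complex of [We, §3].

*Proof.* For a Young subgroup $H$, let $r(H)$ be $d$ minus the number of its orbits. Let $M_H\subset R_H$ be the submodule spanned by the words that generate $H$. We show by induction on $r(H)$ that the connected part of $\mathrm{Tor}_p^R(M_H,R_K)$ lives in weights $\le p+r(H)$.

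Filter $R_H/M_H$ by the value of $r$ on the subgroup that a word generates. The graded pieces are sums of modules $M_{H'}$ with $r(H')<r(H)$. Now take connected parts in the exact sequence
$$\mathrm{Tor}^R_{p+1}(R_H/M_H,R_K)\to\mathrm{Tor}^R_p(M_H,R_K)\to\mathrm{Tor}^R_p(R_H,R_K).$$
The left term lives in weights $\le p+r(H)$ by induction. The right term lives in weight $p$ by Proposition 3. This proves the claim.

Finally take $H=S_d$, and note that $\mathrm{Tor}^R(M,R_K)$ equals its connected part. ∎

## 4. Removing one sheet at a time

For $T\subset\{1,\dots,d\}$, let $S_T\subset S_d$ be the symmetric group on $T$. Write $R_T$ and $C^T$ for $R_{S_T}$ and $C^{S_T}$.

**Proposition 5.** *Let $|T|\ge2$, and let $K$ be a proper Young subgroup of $S_T$. Then $M\otimes^L_{R_T}R_K$ is $(2d-1-|T|)$-small.*

*Proof.* We use descending induction on $|T|$. The case $|T|=d$ follows from Corollary 4.

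Otherwise choose $j\notin T$, and put
$$T'=T\cup\{j\},\qquad A=R_{T'},\qquad\varphi=2d-1-|T'|.$$
Let $F=C^T(M,R_K)$. It is a complex of left $A$-modules, through left multiplication on $M$. We must show that $F$ is $(\varphi+1)$-small.

For each orbit $O\subset T$ of $K$, let $K_O$ be the Young subgroup obtained by adjoining $j$ to the block $O$. It is a proper subgroup of $S_{T'}$, since $K$ has at least two orbits on $T$. Let $J\subset A$ be the ideal spanned by the words that do not lie in any single $K_O$, and put $E=A/J$. There is an exact sequence of right $A$-modules
$$0\to\bigoplus_OI_O\to E\to R_K\to0,\qquad I_O=\ker(R_{K_O}\to R_K).\tag{1}$$
We prove three facts.

*(i) $\mathrm{Tor}_r^A(E,\Bbbk)$ lives in weights $\le r+1$.*

By Lemma 2, $\mathrm{Tor}^A_r(R_K,\Bbbk)$ and $\mathrm{Tor}^A_r(R_{K_O},\Bbbk)$ live in weight $r$. So $\mathrm{Tor}^A_r(I_O,\Bbbk)$ lives in weights $\le r+1$. Now use (1).

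*(ii) $E\otimes_A^LF$ is $(\varphi+1)$-small.*

By induction and reversal, $R_K\otimes^L_AM$ and $R_{K_O}\otimes_A^LM$ are $\varphi$-small. By Lemma 2,
$$\mathrm{Tor}_r^{R_{K_O}}(I_O,\Bbbk)\cong\mathrm{Tor}_{r+1}^{R_{K_O}}(R_K,\Bbbk)$$
lives in weight $r+1$. The mirror image of Lemma 1 then shows that
$$I_O\otimes^L_AM\simeq I_O\otimes^L_{R_{K_O}}(R_{K_O}\otimes^L_AM)$$
is $(\varphi+1)$-small. By (1), so is $E\otimes^L_AM$. Finally,
$$E\otimes^L_AF\simeq(E\otimes^L_AM)\otimes^L_{R_T}R_K,$$
and Lemma 1 applies with $e=0$, by the mirror image of Lemma 2.

*(iii) $J$ annihilates $H_*(F)$.*

Let $t$ be a transposition in $S_T\setminus K$. Define $h:[t]\otimes F_p\to F_{p+1}$ by the exchange
$$h[t|x|a_1|\cdots|a_p|y]=[txt^{-1}|t|a_1|\cdots|a_p|y].$$
Then $\lambda_1h$ is left multiplication by $t$, and $\rho_1h=0$ because $t\notin K$. Also $\lambda_{i+1}h=h\lambda_i$ and $\rho_{i+1}h=h\rho_i$. So $\partial h+h\partial$ is left multiplication by $t$, and $t$ annihilates $H_*(F)$.

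A word in $J$ either contains such a letter $t$, or contains two letters $(ja)$ and $(jb)$ with $a,b$ in different orbits of $K$. Braid moves can carry chosen letters, unchanged, to the right end of a word. In the second case, one more move replaces the pair $(ja),(jb)$ by $(jb),(ab)$. Thus every word in $J$ is braid-equivalent to one that ends in a letter of $S_T\setminus K$. This proves (iii).

Now consider the spectral sequence
$$\mathrm{Tor}_r^A(E,H_qF)\Rightarrow H_{r+q}(E\otimes_A^LF).$$
By (iii), its term in position $(0,p)$ is $H_pF$. Assume inductively that $H_qF$ lives in weights $\le3q+\varphi+1$ for all $q<p$.

The differentials into position $(0,p)$ start at positions $(r,p-r+1)$ with $r\ge2$. By (i) and the mirror image of Lemma 1, their sources live in weights at most
$$3(p-r+1)+(\varphi+1)+(r+1)=3p+\varphi+1-2(r-2)\le3p+\varphi+1.$$
So in weights greater than $3p+\varphi+1$, the object $H_pF$ injects into $H_p(E\otimes^L_AF)$. The latter vanishes in those weights by (ii). ∎

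Write $R_\tau$, $V_\tau$ and $C^\tau$ for the constructions attached to the group $\langle\tau\rangle$. Taking $T=\{1,2\}$ and $K$ trivial gives the following.

**Corollary 6.** *The complex $C^\tau(M,\Bbbk)$ is $(2d-3)$-small.*

## 5. Proofs of Theorems A and B

The next lemma is Quillen's standard argument; compare [HV, §1].

**Lemma 7.** *Let $X$ be a right $R_\tau$-module such that $C^\tau(X,\Bbbk)$ is $\varphi$-small. The map*
$$s_{n,i}:H_i(B_{n-1};X_{n-1})\to H_i(B_n;X_n)$$
*induced by $\tau$ is surjective for $n>3i+\varphi$ and injective for $n>3i+3+\varphi$.*

*Proof.* Terms of negative weight are understood to be zero. By Shapiro's lemma, the $B_n$-hyperhomology of $C^\tau(X,\Bbbk)_n$ is the abutment of a spectral sequence with
$$E^1_{p,q}=H_q(B_{n-p};X_{n-p}).$$
The abutment vanishes in total degree $t$ if $n>3t+\varphi$.

The $p$ faces differ by braids on the last $p$ strands. These commute with $B_{n-p}$ and act trivially on $E^1_{p,q}$. So $d^1$ is the stabilization map for odd $p$, and zero for even $p$. Therefore
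$$E^2_{p,q}=\operatorname{coker}s_{n-p,q}\quad(p\text{ even}),\qquad E^2_{p,q}=\ker s_{n-p+1,q}\quad(p\text{ odd}).$$

Use induction on $i$. For $q<i$, the term $E^2_{p,q}$ vanishes if $p$ is even and $n>3q+\varphi+p$, or if $p$ is odd and $n>3q+\varphi+p+2$. When $p\ge2$, the relevant bound is at most $3(p+q-1)+\varphi$.

Let $\epsilon\in\{0,1\}$ and $n>3(i+\epsilon)+\varphi$. Then all higher differentials into position $(\epsilon,i)$ vanish, and none leave it. Hence $E^2_{\epsilon,i}=E^\infty_{\epsilon,i}=0$. The two values of $\epsilon$ give the two assertions. ∎

**Proof of Theorem A.** We have $H_i(B_n;M_n)=H_i(\mathrm{CHur}_n;\Bbbk)$. By Corollary 6 and Lemma 7,
$$H_i(\mathrm{CHur}_n,\mathrm{CHur}_{n-1};\Bbbk)=0\qquad\text{for }n\ge3i+2d-2.$$
This holds for every field $\Bbbk$. The integral relative homology groups are finitely generated, so they vanish in the same range. The long exact sequence of the pair gives the theorem. ∎

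Combining Theorem A with (F3), every component $Z$ of $\mathrm{CHur}_n$ satisfies
$$H^i(\mathrm{Conf}_n;\mathbb Q)\xrightarrow{\ \sim\ }H^i(Z;\mathbb Q)\qquad\text{for }n\ge3i+2d.\tag{2}$$

For $\sigma\in S_d$, let $X_n(\sigma)\subset\mathrm{CHur}_n$ correspond to the words with product $\sigma$. For even $n>2d$, the space $X_n(1)$ is connected by (F2). So is $X_{n-1}(a)$ for every transposition $a$, by Theorem A with $i=0$ and a relabelling of the sheets.

**Proof of Theorem B.** We may assume $g\ge3$. Put $n=2g+2d-2$. The condition $i\le(2g-2)/3$ is then exactly $n\ge3i+2d$.

The direct image of $\mathbb Q$ under the branch map $\mathcal P_{d,g}\to\mathrm{Conf}_n(\mathbb P^1)$ is a $\mathrm{PGL}_2$-equivariant local system $\mathbb Q\oplus\mathcal L$. The base is the union of the open set $\mathrm{Conf}_n$ and the smooth divisor $\mathrm{Conf}_{n-1}$ of configurations containing $\infty$. The parts of $\mathcal P_{d,g}$ over these two strata are finite quotients of the connected spaces $X_n(1)$ and $X_{n-1}(\tau)$.

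By (2) and transfer, the outer terms of the Gysin sequence
$$H^{i-2}(\mathrm{Conf}_{n-1};\mathcal L)\to H^i(\mathrm{Conf}_n(\mathbb P^1);\mathcal L)\to H^i(\mathrm{Conf}_n;\mathcal L)$$
vanish for $i\le(2g-2)/3$. Hence so does the middle term.

Put $\mathcal B=[\mathrm{Conf}_n(\mathbb P^1)/\mathrm{PGL}_2]$. The spectral sequence of $\mathcal B\to B\mathrm{PGL}_2$ gives $H^i(\mathcal B;\mathcal L)=0$ in the same range. So in that range $H^i(\mathcal H_{d,g};\mathbb Q)=H^i(\mathcal B;\mathbb Q)$.

It remains to see that $\mathcal B$ is rationally acyclic. It has the finite cover $[\mathrm{Conf}_{n-1}/\mathrm{Aff}]$, where $\mathrm{Aff}$ is the affine group of $\mathbb C$. The discriminant shows that an orbit map $\mathrm{Aff}\to\mathrm{Conf}_{n-1}$ is nonzero on $H_1(-;\mathbb Q)$, so it is a rational homology equivalence. This cover is therefore rationally acyclic, and by transfer so is $\mathcal B$. ∎

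## 6. Proof of Theorem C

Let $d\ge3$, $g\ge3$ and $n=2g+2d-2$. The covers have no automorphisms, so $\mathcal P=\mathcal P_{d,g}$ is a smooth irreducible variety with a universal curve. Let $\mathcal S$ be the group of rational sections of its relative Picard scheme. Every such section is regular [Wo, Proposition 2].

Write $L=f^*\mathcal O(1)$, and let $D$ be the ramification divisor. In additive notation $D=\omega_C+2L$, so we must show that $D$ and $L$ form a basis of $\mathcal S$. We bound the rank of $\mathcal S$ by a twisted form of Theorem A, and control divisibility by monodromy.

### Twisted coefficients

For a word $w$, let $\Sigma_w$ be the corresponding branched cover of the disc. Let $\mathbb H$ be the local system with fibres $H^1(\Sigma_w;\mathbb Q)$.

**Lemma 8.** $\dim H^1(X_n(1);\mathbb H)\le1$.

*Proof.* Take $\Bbbk=\mathbb Q$. Put $M'(w)=H_1(\Sigma_w;\mathbb Q)$ for connected $w$, and $M'(w)=0$ otherwise. Lifts of braids and the inclusions $\Sigma_w\subset\Sigma_{w\tau}$ make $M'$ a right $R_\tau$-module.

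The complex $C^\tau(M,\mathbb Q)(w)$ has as basis the systems $\alpha$ of tethers with monodromy $\tau$ such that the cover is connected over the complement of $\alpha$. Each tether lifts to an arc from sheet $1$ to sheet $2$ through a ramification point. Let $\tilde\alpha$ be the union of these arcs. Intersection numbers with the arcs give an exact sequence
$$0\to H_1(\Sigma_w\setminus\tilde\alpha)\to H_1(\Sigma_w)\to\mathbb Q^\alpha\to0.$$
Summing over $\alpha$ gives an exact sequence of complexes
$$0\to C^\tau(M',\mathbb Q)(w)\to C^\tau(M,\mathbb Q)(w)\otimes H_1(\Sigma_w)\to Q(w)\to0.$$
The complex $Q$ has as basis the systems with one marked tether. The face that forgets the marked tether is zero.

Filter $Q$ by the number $j\ge1$ of tethers from the marked one to the last. The graded pieces are $C^\tau(M,\mathbb Q)\otimes V_\tau^{\otimes j}$, shifted up in degree by $j$. By Corollary 6, $H_{p+1}(Q)$ lives in weights at most
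$$\max_{j\ge1}\,\bigl(3(p+1-j)+2d-3+j\bigr)=3p+2d-2.$$
So $C^\tau(M',\mathbb Q)$ is $(2d-2)$-small.

By Lemma 7, the map $H_1(B_\nu;M'_\nu)\to H_1(B_{\nu+1};M'_{\nu+1})$ is injective for $\nu\ge2d+4$. Since $g\ge3$, this includes all $\nu\ge n$. Restrict to words with product $1$, stabilize an even number of times, and dualize. We see that it suffices to prove $\dim H^1(X_\nu(1);\mathbb H)\le1$ for even $\nu\gg0$.

Let $Y\to X_\nu(1)$ be the universal affine curve, and let $\pi:Y\to\mathrm{Conf}_\nu\times\mathbb C$ be the natural finite map. Let $\Delta\subset \mathrm{Conf}_\nu\times\mathbb C$ be the universal branch divisor, and put $U=Y\setminus\pi^{-1}(\Delta)$.

Let $\xi\in H^2(Y;\mathbb Q)$. By (F4), $\xi|_U=\pi^*\eta$ for some $\eta\in H^2(\mathrm{Conf}_{\nu,1};\mathbb Q)$. Then $(\deg\pi)\eta$ is the restriction of $\pi_*\xi$, which lies in $H^2(\mathrm{Conf}_\nu\times\mathbb C;\mathbb Q)=0$. So $\xi|_U=0$. Thus $H^2(Y;\mathbb Q)$ is spanned by the classes of the components of $\pi^{-1}(\Delta)$.

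We have $\pi^*\Delta=2D+D'$, where $D'$ consists of the unramified points over branch points. Both $D$ and $D'$ are irreducible. To see this, place the distinguished branch point last. Braids on the other points act transitively on the words with a given last letter $a$, because $X_{\nu-1}(a)$ is connected. In particular, the neighbouring letter can be made any transposition. Carrying the last point around its neighbour then relabels the sheets over it by that transposition.

Since $2[D]+[D']=\pi^*[\Delta]=0$, we obtain $\dim H^2(Y;\mathbb Q)\le1$. By (F3), $H^3(X_\nu(1);\mathbb Q)=0$. The Leray spectral sequence of $Y\to X_\nu(1)$ therefore exhibits $H^1(X_\nu(1);\mathbb H)$ as a subquotient of $H^2(Y;\mathbb Q)$. ∎

### Divisibility

**Lemma 9.** *Let $\ell$ be a prime, and suppose $\ell s=aD+bL$ with $s\in\mathcal S$ and $a,b\in\mathbb Z$. Then $\ell$ divides $a$ and $b$. If $a=b=0$, then $s=0$. Moreover, the monodromy over $\mathcal P$ fixes no nonzero vector of $H^1(C;\mathbb Q)$.*

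*Proof.* Work over $X_n(1)$, and put $C^\circ=C\setminus(D\cup f^{-1}(\infty))$. The $\ell$-th root $s$ of $\mathcal O(aD+bf^{-1}(\infty))$ determines a cyclic cover of $C^\circ$, and hence a class $\phi\in H^1(C^\circ;\mathbb Z/\ell)$. With the appropriate sign convention, $\phi$ has value $a$ on small loops around points of $D$, and value $b$ on small loops around the poles.

The class $\phi$ is locally constant in the family, so it is invariant under monodromy. As $X_n(1)$ is connected, we may examine it at any connected word with product $1$.

Take two adjacent branch points with equal monodromy, and a disc containing just these two. The ramified component of its preimage is an annulus $A$.

*Claim: if $A$ does not separate $C$, then $\phi$ has value $a$ on each boundary circle of $A$, oriented counterclockwise over the disc.*

The half twist of the two branch points lifts to a homeomorphism $\theta$ of $C^\circ$, supported in $A$ up to isotopy. After the punctures are filled, $\theta$ is the Dehn twist about the core of $A$. Choose a loop $\delta\subset C^\circ$ that crosses $A$ once. Then $\gamma=\theta\delta-\delta$ is a cycle in $A\setminus D$ which generates $H_1(A)$, and $\phi(\gamma)=0$.

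On $A$, the map $\theta$ is the monodromy of the family
$$y^2=z^2-\varepsilon e^{it},\qquad|z|\le1,\quad0\le t\le2\pi,$$
with $\varepsilon>0$ small. Let $\psi\in H^1(A\setminus D;\mathbb Z)$ be the winding number of $y$. It has value $1$ around each ramification point and on each boundary circle. Throughout the family, $y$ vanishes only at the ramification points and stays close to $\pm z$ on the boundary. Hence $\psi(\gamma)=0$.

The class $\phi-a\psi$ vanishes on the loops around both ramification points, so it extends over $A$. It also vanishes on $\gamma$, so it is zero. This proves the claim.

For $k=2$ and $k=3$, take a word $\tau^{2k}w'$, where $w'$ has product $1$ and its letters generate the symmetric group on $\{2,\dots,d\}$. Such a word exists because $d\ge3$ and $n-2k\ge2d-4$. The $k$ pairs of letters $\tau$ give $k$ nonseparating annuli.

Outside the corresponding discs, sheet $1$ is a sphere with $k$ holes and one pole. The homology relation among its boundary curves gives $ka+b\equiv0\pmod\ell$. Using both values of $k$, we get $a\equiv b\equiv0\pmod \ell$.

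Finally take the word $\tau^{2g+2}(23)^2(34)^2\cdots(d-1\ d)^2$. The adjacent pairs among its first $2g+1$ letters give a chain of $2g$ curves, which form a basis of $H_1(C;\mathbb Z)$. If $a=b=0$, then $\phi\in H^1(C;\mathbb Z/\ell)$ vanishes on this basis by the claim, so $s=0$. The Dehn twists about these curves lie in the monodromy group, and they have no common nonzero fixed vector in $H^1(C;\mathbb Q)$. ∎

### Conclusion

Let $\mathcal S^0\subset\mathcal S$ be the subgroup of sections of degree zero. By Lemma 9, the relative Jacobian has no constant part. So $\mathcal S^0$ is finitely generated, by the Lang–Néron theorem.

The exponential sequence of the relative Jacobian gives a homomorphism
$$\mathcal S^0\to H^1(\mathcal P;H^1(C;\mathbb Z)).$$
A section in the kernel lifts to the Lie algebra bundle, so it is analytically divisible by every positive integer. Each such division is a section of a finite étale cover of $\mathcal P$, and hence is algebraic. By finite generation, the kernel is zero.

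The quotient $X_n(1)/S_d$ is a dense Zariski open subset of $\mathcal P$, and restriction to such a subset is injective on $H^1$. Therefore
$$\mathcal S^0\otimes\mathbb Q\hookrightarrow H^1\bigl(X_n(1);H^1(C;\mathbb Q)\bigr)^{S_d}.$$
Residues at the poles give an exact sequence of local systems
$$0\to H^1(C;\mathbb Q)\to\mathbb H\to\mathrm{Std}\to0.$$
Here $\mathrm{Std}$ is constant on $X_n(1)$, with fibre the standard $(d-1)$-dimensional representation of $S_d$. It has no $S_d$-invariants, so $\mathcal S^0\otimes\mathbb Q$ injects into $H^1(X_n(1);\mathbb H)$. By Lemma 8, $\mathcal S^0$ has rank at most $1$, and $\mathcal S$ has rank at most $2$.

Lemma 9 with $s=0$ shows that $D$ and $L$ are independent. The lemma also shows that $\mathcal S$ is torsion-free, and then that $\mathcal S/\langle D,L\rangle$ has no element of prime order. This quotient has rank zero, so it is trivial. This proves Theorem C. ∎
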